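\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathsf K}
\newcommand{\MM}{\mathsf M}
\newcommand{\Knr}{K_{\mathrm{nr}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\RigDA}{RigDA}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
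\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A Jacquet--Langlands correspondence by formal cycles for quaternionic Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a quaternionic Shimura variety of dimension $d$ that is uniformized, at a prime $p$, by a product of Drinfeld half planes. The Tate conjecture predicts that the Jacquet--Langlands correspondence between $X$ and certain Shimura curves $C_1,\dots,C_d$ is induced by an algebraic cycle on $C_1\times\dots\times C_d\times X$. We construct such a correspondence modulo every power of $p$, as a class in the continuous $K$-theory of a semistable model. For every $\ell$, it identifies the $\ell$-adic cohomology attached to an eigenform on $X$ with the tensor product of the corresponding pieces for the curves.

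We then take an arbitrary product $Y$ of such varieties. We show that in each codimension the rank of the group of these ``formal cycles'', modulo homological equivalence, equals the dimension of the space of Tate classes. The Tate conjecture for $Y$ is therefore equivalent to the algebraizability of formal cycles. We do not prove that they algebraize.

\section{Introduction}

Suppose that a Hilbert eigenform $f$ of parallel weight two transfers to a quaternion algebra that is split at $d$ real places. The associated Shimura variety $X$ then carries a Galois representation of rank $2^d$, a tensor product of $d$ conjugates of the representation attached to $f$. If $f$ is square integrable at a finite place, each factor occurs in a Shimura curve. The Tate conjecture asks for an algebraic cycle that relates $X$ to the product of these curves. It also asks for cycles relating the varieties attached to two algebras that are split at the same real places. For $d=1$ such cycles exist by Faltings' theorem \cite{Fa}. For $d\geq 2$ no general construction is known.

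One line of attack works over $\CC$. Oda \cite{Od} conjectured the corresponding factorization of Hodge structures. Ichino and Prasanna \cite{IP} construct Hodge classes inducing the Jacquet--Langlands correspondence between two algebras with the same split real places. These are cohomology classes, and their method attaches no cycle to them.

A second line works in characteristic $p$. Following Ribet \cite{Ri2}, Helm \cite{He} described strata of the special fiber of a $U(2)$ Shimura variety in terms of Shimura varieties of other signatures. He used this to identify the extreme pieces of the weight filtration with algebraic modular forms. His method has been developed much further by Tian--Xiao \cite{TX}, Xiao--Zhu \cite{XZ}, van den Hove \cite{vdH} and van Hoften--Sempliner \cite{vHS}. It produces actual correspondences, but on special fibers or Igusa stacks. It compares one Shimura variety with another, and does not express a variety as a tensor product of smaller ones.

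Here we construct correspondences in characteristic $p$ that do give the tensor factorization, and that deform to all orders in the direction of characteristic zero. We assume that $X$ admits $p$-adic uniformization. By a \emph{formal cycle} we mean a class in the rational Grothendieck group of the special fiber of a semistable model $\CY$ that lifts to continuous $K$-theory. In particular, a fixed multiple of it extends compatibly to $\CY/p^n$ for all $n$. Our results are the following.

\begin{enumerate}
\item The tensor factorization of the $f$-part of the cohomology of $X$ is induced by a formal cycle (Theorem~\ref{thm:JL}).
\item Let $Y$ be any product of uniformized quaternionic Shimura varieties, over any totally real fields and of any dimensions. For all $r$ and $\ell$, the classes of formal cycles of codimension $r$ form a $\QQ$-vector space whose dimension is that of the space of Tate classes in $H^{2r}(Y,\QQ_\ell(r))$ (Theorem~\ref{thm:rank}).
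\item On the part of the cohomology that comes from eigenforms with rational eigenvalues, the formal cycles span exactly the $p$-adic Tate classes (Theorem~\ref{thm:span}).
\end{enumerate}

The second statement also counts the Tate classes in the situation of \cite{IP}, and those that arise from base change. It shows that the Tate conjecture for $Y$ is equivalent to the algebraization of formal cycles, which is the step left open in the $p$-adic variational Hodge conjecture \cite{BEK}. We fall short of the Tate conjecture by exactly this step. Outside the cases of Theorem~\ref{thm:span}, and in particular for $\ell\ne p$, we also do not prove that the classes we construct are invariant under more than a decomposition group at $p$.

Sections~\ref{sec:basic} and \ref{sec:formal} recall what we need about Shimura varieties and rigid analytic motives. By a theorem of Binda, Lundemo, Merici and Park \cite{BLMP}, constructing a formal cycle amounts to finding a class that is both rational, for a rational structure defined by the special fiber, and in the Hodge filtration. Rational structures of this kind, and the problem of whether such classes are algebraic, go back to Raskind and Xarles \cite{RX,Ra}. A Galois isomorphism respects the Hodge filtration but has no reason to be rational, so the task is to compute periods.

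Section~\ref{sec:exact} relates $X$ to a Shimura variety of dimension $d-1$ by an exact sequence, in the spirit of \cite{Ri2} and \cite{He}. Its maps are rational and also respect Hodge filtrations. In section~\ref{sec:periods} we use $d$ such sequences to confine the period matrix to a commutative algebra of dimension $2^d$. The global Galois representation then eliminates all but $d$ of the coefficients of its logarithm. The use of transversality to constrain periods follows Besser and de Shalit \cite{BdS}. Related product formulas for automorphic $\CL$-invariants appear in \cite{Sp,FG}. Section~\ref{sec:tate} treats products, using two facts about $\ssl_2$ that are proved in the appendix.

We regard $\Qb$ as a subfield of $\CC$, and fix an embedding $\Qb\to\Qb_p$. \'Etale cohomology is always geometric. A \emph{Tate class} is a class fixed by some open subgroup of the Galois group of a number field of definition. The letter $K$ denotes a finite extension of $\QQ_p$, with ring of integers $\OO$, residue field $k$ and maximal unramified subfield $\Knr$. We take $K$ so large that the finitely many varieties under discussion, and their algebraic classes and $p$-adic Tate classes, are defined over it.

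\section{Basic definitions}\label{sec:basic}

Let $F$ be a totally real field, and let $B$ be a quaternion algebra over $F$ that is split at exactly $d\geq1$ real places $\tau_1,\dots,\tau_d$. Each $\tau_i\colon F\to\Qb\subset\Qb_p$ determines a prime $\pp_i$ of $F$ above $p$. Put $S=\{\pp_1,\dots,\pp_d\}$.

\begin{definition}
The Shimura variety $X/\Qb$ attached to $B^\times$ and a level $U$ is \emph{uniformized} if the $\pp_i$ are distinct, $B$ is ramified at each of them, and $U=U^S\prod_i\OO_{B,\pp_i}^\times$ with $U^S$ sufficiently small.
\end{definition}

Fix such an $X$. It is smooth and projective of dimension $d$. Let $\overline B$ be the totally definite algebra obtained from $B$ by changing the invariants at all the $\tau_i$ and $\pp_i$. For $I\subset\{1,\dots,d\}$, let $B_I$ be obtained from $\overline B$ by changing them back for $i\in I$. All these algebras have the same group of finite ad\`eles away from $S$.

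Let $\Gamma$ be the group of $b\in\overline B{}^\times/F^\times$ whose reduced norm has even valuation at each $\pp_i$. It acts on the discrete set
$$Z=F^\times\backslash\bigl((2\ZZ)^d\times\overline B{}^\times(\Af^S)/U^S\bigr),$$
where the action on $(2\ZZ)^d$ is by these valuations. It also acts on the Drinfeld half plane $\Omega_i=\PP^1_K-\PP^1(F_{\pp_i})$, and on the associated Bruhat--Tits tree. Let $\CE_i$ be the set of edges of this tree, and let $\CV_i^0$ and $\CV_i^1$ be the sets of even and odd vertices. The group $\Gamma$ preserves parity. The smallness of $U^S$ is taken to include the requirement that $\Gamma$ act freely on $\prod_i(\CE_i\sqcup\CV^0_i\sqcup\CV_i^1)\times Z$. There are finitely many orbits. Set
$$X_I=\Gamma\backslash\Bigl(\prod_{i\in I}\Omega_i\times\prod_{i\notin I}\CE_i\times Z\Bigr).$$
For $j\notin I$ and $a\in\{0,1\}$, define $X_I^{j,a}$ in the same way, with $\CV_j^a$ in place of $\CE_j$.

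\begin{theorem}[$p$-adic uniformization \cite{RZ,Va,BZ}]
For $K$ large, $X_I$ is the analytification of the Shimura variety for $B_I^\times$ whose level is $U^S$ away from $S$, maximal at $\pp_i$ for $i\in I$, and Iwahori at $\pp_i$ for $i\notin I$. The same holds for $X_I^{j,a}$, with maximal level at $\pp_j$. These identifications respect the Hecke correspondences away from $S$.
\end{theorem}

Thus $X_{\{1,\dots,d\}}=X$. The $C_i=X_{\{i\}}$ are Shimura curves, and functions on the finite set $X_\emptyset$ are algebraic modular forms for $\overline B$.

Let $\TT$ be the $\QQ$-algebra of spherical Hecke operators at the good primes not dividing $p$. Let $f$ be a cuspidal Hilbert eigenform of parallel weight two that contributes to the cohomology of $X$. Write $\mm\subset\TT$ for its maximal ideal and $L=\TT/\mm$ for its Hecke field. At each $\pp_i$ the local component of $f$ is an unramified twist of the Steinberg representation. It has a line of Iwahori-fixed vectors and no spherical vector. In particular $f$ is not a CM form.

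Put $\mu=\dim_LH^0(X_\emptyset,\QQ)_\mm$. The full Hecke algebra of $U^S$ acts on the $\mm$-part of the cohomology of each $X_I$ through the matrix algebra $M_\mu(L)$. Choose an element $e$ of this Hecke algebra that acts on these $\mm$-parts as a primitive idempotent, and as zero on the rest of the cohomology. Set
$$M_{I,\ell}=eH^*(X_I,\QQ_\ell).$$
The $\mm$-part of $H^*(X_I,\QQ_\ell)$ is a sum of $\mu$ copies of $M_{I,\ell}$, identified with one another by Hecke correspondences.

\begin{proposition}\label{prop:known}
Let $\ell$ be any prime.
\begin{enumerate}
\item[(a)] $M_{I,\ell}$ lies in degree $|I|$, and is free of rank $2^{|I|}$ over $L\otimes\QQ_\ell$. Moreover $H^*(X_I^{j,a},\QQ_\ell)_\mm=0$.
\item[(b)] $H^*(X,\QQ_\ell)$ is the direct sum of its $\mm$-parts, as $f$ varies, and a Hecke-stable subspace spanned by algebraic classes.
\item[(c)] For $I\neq\emptyset$ there is an $L\otimes\QQ_\ell$-linear isomorphism
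$$M_{I,\ell}\cong\bigotimes_{i\in I}M_{\{i\},\ell}\qquad(\text{tensor product over }L\otimes\QQ_\ell)$$
that is equivariant for an open subgroup of the Galois group. On an open subgroup, the determinant of $M_{\{i\},\ell}$ is the inverse of the cyclotomic character.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a) and (b) follow from Matsushima's formula and the Jacquet--Langlands correspondence. The complement in (b) comes from one-dimensional automorphic representations. It is spanned by monomials in the Chern classes of the automorphic line bundles on the connected components. Part (c) is due to Langlands \cite{La} and Reimann \cite{Re} up to semisimplification. Semisimplicity for non-CM forms is due to Nekov\'a\v r \cite{Ne}. Different normalizations of the canonical models change these representations only by characters of finite order, which do not matter here.
\end{proof}

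\section{Formal cycles}\label{sec:formal}

Let $Y/K$ be smooth and projective, with a projective semistable model $\CY/\OO$. Put $\CY_n=\CY\otimes\OO/p^n$, and let
$$\KK_0^{\rm cts}(\CY)=\pi_0\operatorname{holim}_n\KK(\CY_n).$$

\begin{definition}
A \emph{formal cycle} of codimension $r$ on $Y$ is an element of $\KK_0(\CY_k)\otimes\QQ$, of Adams weight $r$, that lies in the image of $\KK_0^{\rm cts}(\CY)\otimes\QQ$.
\end{definition}

An algebraic cycle on $Y$ extends to the regular scheme $\CY$, and so gives a formal cycle. The following theorem extends the results of \cite{BEK,AMMN} for good reduction.

\begin{theorem}[\cite{BLMP}]\label{thm:BLMP}
A class in $\KK_0(\CY_k)\otimes\QQ$ lifts to $\KK_0^{\rm cts}(\CY)\otimes\QQ$ if and only if its Hyodo--Kato Chern character maps into $\bigoplus_r\Fil^rH^{2r}_{\rm dR}(Y)$ under the Hyodo--Kato isomorphism.
\end{theorem}

To describe the classes that come from the special fiber, we use the category $\RigDA(K)$ of rigid analytic motives with rational coefficients \cite{Ay,AGV}. A smooth rigid space $V$ has a motive $\MM(V)$. This functor satisfies descent, and takes products to tensor products. We call a motive \emph{Tate} if it lies in the thick subcategory generated by the $\QQ(a)$. We use two facts from \cite{BGV}, for a fixed uniformizer of $K$.

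First, the subcategory generated by motives of good reduction is tensor equivalent to the category of pairs $(\Psi M,N)$. Here $\Psi M$ is an object of the category $\DA(k)$ of motives over $k$, and $N\colon\Psi M\to\Psi M(-1)$ is a monodromy operator. For a Tate motive $M$, put
$$T^n_a(M)=\Hom_{\DA(k)}(\Psi M,\QQ(a)[n]),\qquad T^n(M)=\bigoplus_aT^n_a(M).$$
We call $a$ the \emph{grade}, and write $T^n(V)$ for $T^n(\MM(V))$. The higher $K$-groups of the finite field $k$ are torsion, so $\Psi M$ is a finite sum of objects $\QQ(a)[n]$. Thus $T$ is a cohomological functor with values in finite-dimensional $\QQ$-vector spaces, and it satisfies the K\"unneth formula. It carries a natural operator $N\colon T^n_a\to T^n_{a-1}$, and the equivalence gives a surjection
\begin{equation}\label{eq:kerN}
\Hom_{\RigDA(K)}(M,\QQ(a)[n])\twoheadrightarrow\ker\bigl(N\mid T^n_a(M)\bigr).
\end{equation}

Second, the usual cohomology theories factor through $\Psi$. For a Tate motive, Hyodo--Kato cohomology is $T^n\otimes\Knr$, with monodromy $N$, and with Frobenius acting on $T^n_a$ by $p^a$. Overconvergent de Rham cohomology is $T^n\otimes K$. For $\ell\neq p$, the $\ell$-adic cohomology is $\bigoplus_aT^n_a\otimes\QQ_\ell(-a)$.

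Suppose now that $Y$ has a Tate motive. Then $T^n(Y)\otimes K=H^n_{\rm dR}(Y)$ has its Hodge filtration, and we set
$$\CZ^r(Y)=\{x\in T^{2r}_r(Y): Nx=0,\ x\in\Fil^r\}.$$

\begin{proposition}\label{prop:formal}
The classes of the formal cycles of codimension $r$ on $Y$ are exactly the elements of $\CZ^r(Y)$. Every element of $\CZ^1(Y)$ is the class of a divisor with rational coefficients.
\end{proposition}

\begin{proof}
In characteristic $p$, $K$-theory agrees rationally with homotopy $K$-theory \cite{We}. So the weight $r$ part of $\KK_0(\CY_k)\otimes\QQ$ is the motivic cohomology group $H^{2r}(\CY_k,\QQ(r))$ \cite{CD}. Let $i$ and $j$ be the inclusions of the special and generic fibers in $\CY$. There is an exact sequence
$$H^{2r}(\CY_k,\QQ(r))\to H^{2r}(\CY_k,i^*j_*\QQ(r))\to H^{2r+1}_{\CY_k}(\CY,\QQ(r)).$$
The last group is a summand of $\KK_{-1}\otimes\QQ$ of the regular scheme $\CY$ with supports in $\CY_k$, so it vanishes. By the comparison of algebraic and analytic specialization functors \cite{AGV}, the middle group is $\Hom_{\RigDA(K)}(\MM(Y),\QQ(r)[2r])$.

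In view of \eqref{eq:kerN}, the weight $r$ part of $\KK_0(\CY_k)\otimes\QQ$ therefore maps onto the kernel of $N$ on $T^{2r}_r(Y)$. The Hyodo--Kato realization of the image of a class is its Chern character. Indeed, both are obtained by pulling back universal classes from Grassmannians. The first claim now follows from Theorem~\ref{thm:BLMP}.

For $r=1$, the determinant of a lift of a multiple of a formal cycle is a compatible system of line bundles on the $\CY_n$. By Grothendieck's existence theorem it comes from a line bundle on $\CY$. (This case is a theorem of Yamashita \cite{Ya}.)
\end{proof}

An element of $\CZ^r(Y)$ has a class in $H^{2r}(Y,\QQ_\ell(r))$ for every $\ell$. For $\ell=p$ this comes from the semistable comparison theorem \cite{Ts}, which gives
\begin{equation}\label{eq:local}
H^{2r}(Y,\QQ_p(r))^{\operatorname{Gal}(\Qb_p/K)}=\{x\in T^{2r}_r(Y)\otimes\QQ_p: Nx=0,\ x\in\Fil^r\}.
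\end{equation}
For every $\ell$, the map $\CZ^r(Y)\otimes\QQ_\ell\to H^{2r}(Y,\QQ_\ell(r))$ is injective.

Let $\CF$ be the tensor category of finite-dimensional graded $\QQ$-vector spaces $T$, equipped with an operator $N$ of degree $-1$ and a finite decreasing filtration on $T\otimes K$. The object $\QQ(-a)$ is a line of grade $a$ whose filtration jumps at $a$. Each $T^n(Y)$ is an object of $\CF$, and
$$\CZ^r(Y)=\Hom_\CF(\QQ(-r),T^{2r}(Y)).$$
Suppose that $Y'$ also has a Tate motive, and that $Y\times Y'$ has a projective semistable model. By Poincar\'e duality and Proposition~\ref{prop:formal}, every morphism $T^n(Y)\to T^n(Y')$ in $\CF$ is induced by a formal cycle of codimension $\dim Y$ on $Y\times Y'$.

For $T$ in $\CF$, put $W_a=\bigoplus_{b\leq a}T_b\otimes K$. We say that $T$ is \emph{split} if $T\otimes K=\Fil^a\oplus\, W_{a-1}$ for all $a$. In that case there is a unique automorphism $u$ of $T\otimes K$ such that
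$$(u-1)W_a\subset W_{a-1},\qquad u(T_a\otimes K)=\Fil^a\cap\, W_a.$$
We call $u$ the \emph{period matrix} of $T$. It determines the filtration. The period matrix of a tensor product of split objects is the tensor product of their period matrices.

\begin{lemma}\label{lem:commute}
Let $T$ and $T'$ be split, with period matrices $u$ and $u'$. Let $g\colon T\otimes K\to T'\otimes K$ be homogeneous of degree $-s$. Then $g(\Fil^a)\subset\Fil^{a-s}$ for all $a$ if and only if $gu=u'g$.
\end{lemma}

\begin{proof}
If $g$ shifts the filtration in this way, it maps $\Fil^a\cap\,W_a$ into $\Fil^{a-s}\cap\,W_{a-s}$. So $u'^{-1}gu$ is homogeneous of degree $-s$. Its component of that degree is $g$, whence $u'^{-1}gu=g$. The converse holds because $\Fil^a=u(\bigoplus_{b\geq a}T_b\otimes K)$.
\end{proof}

\section{An exact sequence}\label{sec:exact}

We return to the varieties $X_I$. For a vertex $v$ of the tree of $\Omega_j$, let $V_v\subset\Omega_j$ be the preimage of the open star of $v$. It is the complement in $\PP^1$ of finitely many disjoint closed discs. For an edge $\epsilon$, let $A_\epsilon$ be the open annulus lying over it.

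The complement of $A_\epsilon$ in $\PP^1$ consists of two closed discs, one on the side of each endpoint. Let $D^a_\epsilon$ be the union of $A_\epsilon$ with the disc on the side of the endpoint of parity $a$. This is an open disc. We use three admissible coverings.

\begin{enumerate}
\item $\Omega_j$ is covered by $\bigsqcup_{v\in\CV_j^0}V_v$ and $\bigsqcup_{v\in\CV_j^1}V_v$, which meet in $\bigsqcup_\epsilon A_\epsilon$.
\item For each $\epsilon$, the line $\PP^1$ is covered by $D^0_\epsilon$ and $D^1_\epsilon$, which meet in $A_\epsilon$.
\item For $v$ of parity $a$, the line $\PP^1$ is covered by $V_v$ and $\bigsqcup_{\epsilon\ni v}D^{1-a}_\epsilon$, which meet in $\bigsqcup_{\epsilon\ni v}A_\epsilon$.
\end{enumerate}

\begin{lemma}\label{lem:tate}
Any product of uniformized quaternionic Shimura varieties has a Tate motive. For $K$ large it has a projective semistable model.
\end{lemma}

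\begin{proof}
An open disc has motive $\QQ$, and $\PP^1$ has motive $\QQ\oplus\QQ(1)[2]$. The second and third coverings then show that $A_\epsilon$ and $V_v$ have Tate motives. Applying the first covering in each factor, we cover $X$ by $2^d$ open sets. Since $\Gamma$ acts freely with finitely many orbits on the index sets, all intersections of these are finite disjoint unions of products of spaces $V_v$ and $A_\epsilon$. So $\MM(X)$ is Tate, and the same follows for products.

Drinfeld's formal models of the $\Omega_i$ give a projective model of $X$. This model, and any product of such models, is \'etale locally a product of semistable curves. A toroidal modification makes it semistable after a finite extension \cite{KKMS}; compare \cite[\S6]{He}.
\end{proof}

Fix $I$ and $j\in I$. Put $n=|I|$ and $I'=I-\{j\}$. For a space $V$ with an action of $\Gamma$, write
$$[V]=\Gamma\backslash\Bigl(V\times\prod_{i\in I'}\Omega_i\times\prod_{i\notin I}\CE_i\times Z\Bigr).$$
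Thus $X_I=[\Omega_j]$ and $X_{I'}=[\CE_j]$. Define
\begin{gather*}
A=\Bigl[\bigsqcup_\epsilon A_\epsilon\Bigr],\qquad D^a=\Bigl[\bigsqcup_\epsilon D^a_\epsilon\Bigr],\qquad V^a=\Bigl[\bigsqcup_{v\in\CV^a_j}V_v\Bigr],\\
P=[\CE_j\times\PP^1],\qquad P^a=[\CV^a_j\times\PP^1].
\end{gather*}
The spaces $A$, $D^a$ and $P$ are locally trivial bundles of annuli, discs and projective lines over $X_{I'}$. Likewise $P^a$ is a $\PP^1$-bundle over $X_{I'}^{j,a}$. All of them have Tate motives, by the proof of the lemma, and the Hecke correspondences away from $S$ act on all of them. The three coverings become
\begin{equation}\label{eq:covers}
X_I=V^0\cup V^1,\qquad P=D^0\cup D^1,\qquad P^a=V^a\cup D^{1-a},
\end{equation}
and in each case the intersection is $A$.

Writing $\partial$ for the Mayer--Vietoris boundary maps, we define
\begin{align*}
\delta_j&\colon T^{n-1}(X_{I'})\longrightarrow T^{n-1}(A)\stackrel{\partial}{\longrightarrow}T^n(X_I),\\
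\rho_j&\colon T^n(X_I)\longrightarrow T^n(A)\stackrel{\partial}{\longrightarrow}T^{n+1}(P)\longrightarrow T^{n-1}(X_{I'})(-1).
\end{align*}
In each line the first arrow is pullback. The last arrow of the second line is integration along the fibers. Let $M_I=eT^{|I|}(X_I)$. This is an object of $\CF$ with an action of $L$, of dimension $2^{|I|}$ over $L$.

\begin{proposition}\label{prop:exact}
The maps $\delta_j$ and $\rho_j$ are Hecke-equivariant morphisms in $\CF$. They give an exact sequence
$$0\longrightarrow M_{I'}\stackrel{\delta_j}{\longrightarrow}M_I\stackrel{\rho_j}{\longrightarrow}M_{I'}(-1)\longrightarrow0,$$
which is strict for the filtrations. Every $M_I$ is split.
\end{proposition}

\begin{proof}
Each arrow in the definitions comes from a Hecke-equivariant morphism of motives. So $\delta_j$ and $\rho_j$ preserve grades, and commute with $N$ and with the Hecke operators.

The spaces involved are partially proper, so their overconvergent de Rham cohomology is the hypercohomology of the analytic de Rham complex. Pullbacks and Mayer--Vietoris boundaries are also defined on the hypercohomology of its stupid truncations. They therefore preserve the Hodge filtrations. Integration along the fibers of $P\to X_{I'}$, a $\PP^1$-bundle over a smooth projective variety, lowers the filtration by one. Thus both maps are morphisms in $\CF$.

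To prove exactness, we localize all cohomology groups at $\mm$. By Proposition~\ref{prop:known}(a), $X_{I'}$ then has cohomology only in degree $n-1$; call this group $H$. The same holds for the disc bundles $D^a$. The cohomology of $P$ is $H$ in degree $n-1$ and $H(-1)$ in degree $n+1$.

In degree $n-1$, the restriction from $P$ to $D^0\sqcup D^1$ is the diagonal $H\to H\oplus H$. The second covering in \eqref{eq:covers} therefore shows that $A$ has cohomology only in degrees $n-1$ and $n$. It also shows that pullback and $\partial$ give isomorphisms
$$H\cong T^{n-1}(A)_\mm,\qquad T^n(A)_\mm\cong H(-1).$$

Next, $T^*(P^a)_\mm=0$, again by Proposition~\ref{prop:known}(a). The third covering gives
$$T^*(V^a)_\mm\oplus T^*(D^{1-a})_\mm\cong T^*(A)_\mm.$$
The second summand accounts for all of degree $n-1$ and for nothing else. So $V^a$ has cohomology only in degree $n$, where it restricts isomorphically to that of $A$.

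The Mayer--Vietoris sequence of the first covering now reads
$$0\to H\stackrel{\delta_j}{\to}T^n(X_I)_\mm\to H(-1)\oplus H(-1)\to H(-1)\to0.$$
The last map is the difference, and the one before it is $(\rho_j,\rho_j)$. Applying $e$ gives the exact sequence.

After tensoring with $\Knr$, the maps become morphisms of admissible filtered $(\varphi,N)$-modules, so they are strict. The object $M_\emptyset$ lies in grade zero and has trivial filtration, so it is split. A strict extension of split objects is split. The last claim follows by induction on $|I|$.
\end{proof}

Let $\nu_j=\delta_j\rho_j$, viewed as an $L$-linear endomorphism of $M_I$ of degree $-1$. It commutes with $N$, has square zero, and maps $\Fil^a$ into $\Fil^{a-1}$.

\begin{lemma}\label{lem:nu}
For $i\in I'$ we have $\nu_i\delta_j=\delta_j\nu_i$ and $\rho_j\nu_i=\nu_i\rho_j$. In particular $\nu_i$ and $\nu_j$ commute.
\end{lemma}

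\begin{proof}
By descent, $\MM(X_I)$ is the object of homotopy $\Gamma$-orbits of
$$\bigotimes_{i\in I}\MM(\Omega_i)\otimes\bigotimes_{i\notin I}\MM(\CE_i)\otimes\MM(Z).$$
The coverings of $\Omega_j$ and of $\CE_j\times\PP^1$ are $\Gamma$-stable. They give $\Gamma$-equivariant morphisms
\begin{align*}
s_j&\colon\MM(\Omega_j)\to\MM\Bigl(\bigsqcup A_\epsilon\Bigr)[1]\to\MM(\CE_j)[1],\\
r_j&\colon\MM(\CE_j)(1)[1]\to\MM(\CE_j\times\PP^1)[-1]\to\MM\Bigl(\bigsqcup A_\epsilon\Bigr)\to\MM(\Omega_j).
\end{align*}
The maps $\delta_j$ and $\rho_j$ are obtained by applying $s_j$ and $r_j$ to the $j$th tensor factor. Similarly, $\nu_i$ is obtained by applying $r_is_i\colon\MM(\Omega_i)(1)\to\MM(\Omega_i)$ to the $i$th factor. The latter morphism has cohomological degree zero, so it commutes with morphisms applied to the other factors.
\end{proof}

\section{Periods}\label{sec:periods}

Let $\Lambda_I=L[\nu_i:i\in I]/(\nu_i^2)$. For $J\subset I$, write $\nu_J=\prod_{i\in J}\nu_i$. Choose a generator $t$ of the $L$-line $M_\emptyset$; this is an algebraic modular form with the eigenvalues of $f$.

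By Proposition~\ref{prop:exact}, the part of $M_I$ of top grade $|I|$ is an $L$-line. The composite of the maps $\rho_j$, taken in increasing order of $j$, sends it isomorphically onto $M_\emptyset$. Let $t_I$ be the element that corresponds to $t$.

\begin{lemma}\label{lem:free}
$M_I$ is a free $\Lambda_I$-module of rank one, generated by $t_I$.
\end{lemma}

\begin{proof}
We first show by induction that $\nu_I\neq0$ on $M_I$. For $j\in I$ and $I'=I-\{j\}$, Lemma~\ref{lem:nu} gives $\nu_I=\delta_j\nu_{I'}\rho_j$. This is nonzero, since $\rho_j$ is surjective and $\delta_j$ is injective.

The grades of $M_I$ lie between $0$ and $|I|$, so in fact $\nu_It_I\neq0$. Every nonzero ideal of $\Lambda_I$ contains $\nu_I$. The annihilator of $t_I$ is therefore zero. Both $\Lambda_I$ and $M_I$ have dimension $2^{|I|}$ over $L$.
\end{proof}

On the curve piece $M_{\{i\}}$ we can thus write
$$N=n_i\nu_i,\qquad u=1+c_i\nu_i,$$
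with $n_i\in L$ and $c_i\in L\otimes_\QQ K$. The monodromy pairing of the Mumford curve $C_i$ is nondegenerate, so $n_i\neq0$. These $2d$ constants determine all the $M_I$.

\begin{proposition}\label{prop:periods}
On $M_I$ we have
$$N=\sum_{i\in I}n_i\nu_i,\qquad u=\prod_{i\in I}(1+c_i\nu_i).$$
\end{proposition}

\begin{proof}
The operator $N$ commutes with $\Lambda_I$. So does $u$, by Lemma~\ref{lem:commute}. By Lemma~\ref{lem:free}, they are given by multiplication by elements of $\Lambda_I$ and $\Lambda_I\otimes K$ respectively. Taking grades into account, we get
$$N=\sum_{i\in I}n_{i,I}\,\nu_i,\qquad\log u=\sum_{\emptyset\neq J\subset I}c_{J,I}\,\nu_J.$$

The surjection $\rho_j$ is $\Lambda_{I'}$-linear and kills $\nu_jM_I$. It commutes with $N$, and with $u$ by Lemma~\ref{lem:commute}. Hence $n_{i,I}=n_{i,I'}$ for $i\in I'$, and $c_{J,I}=c_{J,I'}$ for $J\subset I'$. It follows that $n_{i,I}=n_i$ and $c_{\{i\},I}=c_i$.

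It remains to show that $c_{J,I}=0$ when $|J|\geq2$. Here we use the global input. For $K$ large, Proposition~\ref{prop:known}(c) with $\ell=p$ and the comparison theorem give an isomorphism of filtered $(\varphi,N)$-modules
$$M_I\otimes\Knr\cong\Bigl(\bigotimes_{i\in I}M_{\{i\}}\Bigr)\otimes\Knr,$$
where the inner tensor product is over $L$. This isomorphism need not be rational. But it preserves grades, since these are the slopes of Frobenius. By Lemma~\ref{lem:commute} it intertwines the two period matrices.

On the right, the logarithm of the period matrix is $\sum_ic_i\nu_i$, which is homogeneous of degree $-1$. So $\log u$ is homogeneous of degree $-1$ on the left as well. Since $\nu_J$ has degree $-|J|$, this finishes the proof.
\end{proof}

\begin{theorem}\label{thm:JL}
Let $X$ be a uniformized quaternionic Shimura variety of dimension $d$, and let $f$ be a cuspidal eigenform that contributes to its cohomology. Put $I=\{1,\dots,d\}$. There is an $L$-linear isomorphism
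$$\iota\colon M_{\{1\}}\otimes_L\dots\otimes_LM_{\{d\}}\longrightarrow M_I$$
in $\CF$, induced by a formal cycle of codimension $d$ on $C_1\times\dots\times C_d\times X$. For every prime $\ell$, the class of this formal cycle induces an isomorphism $\bigotimes_iM_{\{i\},\ell}\cong M_{I,\ell}$. It also induces an isomorphism of the corresponding filtered de Rham cohomology groups.
\end{theorem}

\begin{proof}
Both sides are free of rank one over $\Lambda_I$. Let $\iota$ be the $\Lambda_I$-linear map that sends $t_{\{1\}}\otimes\dots\otimes t_{\{d\}}$ to $t_I$. It preserves grades. By Proposition~\ref{prop:periods} it commutes with $N$ and $u$. So it is an isomorphism in $\CF$.

The K\"unneth projection and the idempotents $e$ give a surjection in $\CF$ from $T^d(C_1\times\dots\times C_d)$ onto the source of $\iota$. Composing, we get a morphism $T^d(C_1\times\dots\times C_d)\to T^d(X)$. By Lemma~\ref{lem:tate} and Proposition~\ref{prop:formal}, it is induced by a formal cycle. Its de Rham and $\ell$-adic realizations, for $\ell\neq p$, are obtained by extension of scalars. For $\ell=p$ we apply the comparison theorem.
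\end{proof}

\begin{remark}
Replacing $t$ by $at$, with $a\in L^\times$, multiplies $\iota$ by $a^{1-d}$. We thus get an isomorphism
$$\bigotimes_{i=1}^dM_{\{i\}}\cong M_I\otimes M_\emptyset^{\otimes(d-1)}$$
that does not depend on $t$. As in \cite{He}, algebraic modular forms make up the extreme grades of $M_I$. Here they also normalize a correspondence on all of $M_I$.
\end{remark}

\section{Tate classes}\label{sec:tate}

Let $Y$ be a finite product of uniformized quaternionic Shimura varieties. The prime $p$ and the embedding $\Qb\to\Qb_p$ are the same for all factors. The totally real fields, quaternion algebras, dimensions and levels may vary.

\begin{theorem}\label{thm:rank}
For every $r$ and every prime $\ell$, the dimension of $\CZ^r(Y)$ over $\QQ$ equals the dimension over $\QQ_\ell$ of the space of Tate classes in $H^{2r}(Y,\QQ_\ell(r))$.
\end{theorem}

\begin{proof}
We extend the coefficients of $\CF$ to $\Qb$, and fix an embedding $\Qb\to\Qb_\ell$. Consider the finitely many objects $M_{\{i\}}$ attached to the factors of $Y$ and to the eigenforms that contribute to them. Each splits into two-dimensional pieces, indexed by the embeddings $\sigma\colon L\to\Qb$.

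Call these pieces $E_\beta$, and call their $\ell$-adic realizations $E_{\beta,\ell}$. On $E_\beta$ the operator $N$ is nonzero, and
$$u=1+\CL_\beta N,\qquad\CL_\beta=(\sigma\otimes1)(c_i/n_i)\in\Qb\otimes_\QQ K.$$

By the K\"unneth formula, Proposition~\ref{prop:known}(b) and Theorem~\ref{thm:JL}, the object $T^{2r}(Y)(r)\otimes\Qb$ is a direct sum of objects of the form
\begin{equation}\label{eq:W}
W=(E_{\beta_1}\otimes\dots\otimes E_{\beta_{2m}})(m),\qquad m\geq0.
\end{equation}
Now use Proposition~\ref{prop:known}(c) in place of Theorem~\ref{thm:JL}. It shows that, on an open subgroup of the Galois group, $H^{2r}(Y,\Qb_\ell(r))$ is the direct sum of the representations
$$W_\ell=(E_{\beta_1,\ell}\otimes\dots\otimes E_{\beta_{2m},\ell})(m),$$
over the same index set. So it suffices to compare $W$ with $W_\ell$.

We first compare the two-dimensional pieces. A nonzero graded map $E_\beta\to E_\gamma$ that commutes with $N$ is an isomorphism, and is unique up to a scalar. By Lemma~\ref{lem:commute}, it respects filtrations exactly when $\CL_\beta=\CL_\gamma$. So $\Hom(E_\beta,E_\gamma)$ has dimension one if $\CL_\beta=\CL_\gamma$, and is zero otherwise.

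On the other hand, apply the case $r=1$ of Proposition~\ref{prop:formal} to a product of two of our curves. It shows that the morphisms in $\CF$ between their groups $T^1$ are the homomorphisms of their Jacobians, up to isogeny. By Faltings' theorem, we conclude that
$$\Hom(E_\beta,E_\gamma)\otimes_{\Qb}\Qb_\ell=\Hom_G(E_{\beta,\ell},E_{\gamma,\ell})$$
for every sufficiently small open subgroup $G$. The same theorem shows that the $E_{\beta,\ell}$ are semisimple.

Let $\CL_1,\dots,\CL_s$ be the distinct values among the $\CL_\beta$ that occur in \eqref{eq:W}. Let $E_1,\dots,E_s$ be corresponding pieces. Then
$$W\cong\Bigl(\bigotimes_cE_c^{\otimes m_c}\Bigr)(m),\qquad W_\ell\cong\Bigl(\bigotimes_cE_{c,\ell}^{\otimes m_c}\Bigr)(m).$$
The grading and the monodromy operator $N_c$ make $E_c$ into the standard representation of $\ssl_2$. So $W$ is a representation of $\ssl_2^s$, in which the vectors of grade zero are those of weight zero for the diagonal $\ssl_2$.

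By Lemma~\ref{lem:commute}, a morphism from the unit object to $W$ is a vector of grade zero that is killed by $N=\sum N_c$ and by $\log u=\sum\CL_cN_c$. By Lemma~\ref{lem:sl2}, these vectors are exactly the invariants of $\ssl_2^s$.

By Lemma~\ref{lem:goursat}, the Zariski closure of the image of $G$ in $\prod_c\operatorname{GL}(E_{c,\ell})$ contains $\SL_2^s$. Each $E_{c,\ell}$ has determinant $\Qb_\ell(-1)$, so $G$ acts trivially on the $\SL_2^s$-invariants of $W_\ell$. These invariants are therefore exactly the Tate classes in $W_\ell$. The two spaces have the same dimension.
\end{proof}

\begin{corollary}
For each $r$, the following are equivalent.
\begin{enumerate}
\item[(a)] The Tate conjecture holds for $Y$ in codimension $r$, for one prime $\ell$.
\item[(b)] It holds in codimension $r$ for every $\ell$.
\item[(c)] Every formal cycle of codimension $r$ on $Y$ has the same cohomology class as an algebraic cycle with rational coefficients.
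\end{enumerate}
In particular, the Tate conjecture holds for $Y$ if $\KK_0(\CY)\otimes\QQ$ and $\KK_0^{\rm cts}(\CY)\otimes\QQ$ have the same image in $\KK_0(\CY_k)\otimes\QQ$.
\end{corollary}

\begin{proof}
The algebraic classes form a subspace of $\CZ^r(Y)$, and $\CZ^r(Y)\otimes\QQ_\ell$ injects into $\ell$-adic cohomology. By Theorem~\ref{thm:rank}, each of the three statements says that this subspace has dimension $\dim\CZ^r(Y)$.
\end{proof}

Theorem~\ref{thm:rank} compares dimensions. For $\ell=p$ we can often identify the spaces themselves.

\begin{theorem}\label{thm:span}
\begin{enumerate}
\item[(a)] Let $H$ be the summand of $H^{2r}(Y,\QQ_p(r))$ obtained by discarding, in each factor of $Y$, the cuspidal eigenforms whose Hecke field is not $\QQ$. Then the span of the classes of formal cycles that lie in $H$ is the space of Tate classes in $H$.
\item[(b)] In Theorem~\ref{thm:JL}, suppose that $L$ has only one prime above $p$. Then the $p$-adic realization of $\iota$ is a Tate class.
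\end{enumerate}
\end{theorem}

\begin{proof}
In case (b), put $Y=C_1\times\dots\times C_d\times X$ and
$$H=\Hom_{L\otimes\QQ_p}\Bigl(\bigotimes_iM_{\{i\},p},\,M_{I,p}\Bigr)\subset H^{2d}(Y,\QQ_p(d)).$$
In both cases $H$ is cut out by algebraic correspondences, and it is a sum of some of the pieces \eqref{eq:W}. The proof of Theorem~\ref{thm:rank} shows that the span of the formal classes in $H$ has the same dimension as the space of Tate classes in $H$. Both spaces lie in the invariants of $\operatorname{Gal}(\Qb_p/K)$. It is enough to show that these local invariants have that dimension too.

By \eqref{eq:local}, the local invariants are computed by the same equations as before, with each $\CL_c$ replaced by its image under
$$\Qb\otimes_\QQ K\longrightarrow\Qb_p\otimes_{\QQ_p}K.$$
By Lemma~\ref{lem:sl2}, we need only check that the distinct $\CL_c$ occurring in one piece $W$ have distinct images.

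In case (a) they all lie in $K$, on which this map is injective. In case (b) they all lie in $(\sigma\otimes1)(L\otimes_\QQ K)$, for a single embedding $\sigma$. Since $L\otimes\QQ_p$ is a field, $\sigma$ embeds it in $\Qb_p$. The map is thus injective on $L\otimes_\QQ K=(L\otimes\QQ_p)\otimes_{\QQ_p}K$.
\end{proof}

\begin{example}
Suppose that $f$ is attached to an elliptic curve $E/F$. By Faltings' theorem, $M_{\{i\}}$ is isomorphic to $T^1(E^{\tau_i})$ by an algebraic correspondence. So there is a formal cycle on
$$E^{\tau_1}\times\dots\times E^{\tau_d}\times X$$
that identifies $\bigotimes_iH^1(E^{\tau_i},\QQ_\ell)$ with $eH^d(X,\QQ_\ell)$ for every $\ell$, and whose $p$-adic class is a Tate class. For $d=1$ it algebraizes, and gives the parametrization of $E$ by a Shimura curve.
\end{example}

\begin{example}
Let $F$ have even degree $d=2m$, and let $p$ split completely in $F$. Let $B$ be ramified exactly at the primes above $p$. Suppose that $f$ is attached to the base change of an elliptic curve over $\QQ$ with multiplicative reduction at $p$. Then all the $M_{\{i\}}$ are isomorphic. The space of Tate classes in $eH^d(X,\QQ_p(m))$ has dimension $\frac1{m+1}\binom{2m}{m}$, and it is spanned by formal cycles. This holds even if $F$ has no subfield of index two, in which case no analogue of the Hirzebruch--Zagier cycles is available.
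\end{example}

\begin{remark}
The varieties of \cite{He} have Iwahori level at an inert prime and are not uniformized, so our theorems do not cover them. To use the same argument there, one would need to replace the bundle of annuli $A\to X_{I'}$, which is what makes the operators $\nu_j$ compatible with the Hodge filtration.
\end{remark}

\section{Appendix: Products of copies of $\ssl_2$}

Let $C$ be an algebraically closed field of characteristic zero. In the $c$th factor of $\ssl_2^s$, write $h_c$ for the standard semisimple element and $N_c$ for the lowering element.

\begin{lemma}\label{lem:sl2}
Let $R$ be a commutative $C$-algebra, and let $\CL_1,\dots,\CL_s\in R$ be distinct. Let $x$ be a vector in a finite-dimensional representation $W$ of $\ssl_2^s$ over $C$. Then $x$ is invariant if and only if it is killed by $\sum h_c$, by $\sum N_c$, and (in $W\otimes R$) by $\sum\CL_cN_c$.
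\end{lemma}

\begin{proof}
An invariant vector is clearly killed by these operators. For the converse, identify $\ssl_2^s$ with $\ssl_2\otimes C^s$. Let $\mathfrak a$ be the annihilator of $x$, which is a Lie subalgebra. For the diagonal $\ssl_2\otimes1$, the vector $x$ is a lowest weight vector of weight zero. So $\mathfrak a\supset\ssl_2\otimes1$.

Since $C$ is infinite, there is a $C$-linear form on $R$ that takes distinct values $\lambda_c$ on the $\CL_c$. Put $\lambda=(\lambda_1,\dots,\lambda_s)\in C^s$. Applying the form to the third equation shows that $\sum\lambda_cN_c\in\mathfrak a$. The adjoint representation of $\ssl_2$ is irreducible, so $\mathfrak a\supset\ssl_2\otimes\lambda$.

As $[\ssl_2,\ssl_2]=\ssl_2$, taking brackets gives $\mathfrak a\supset\ssl_2\otimes\lambda^n$ for all $n\geq0$. The powers of $\lambda$ span $C^s$.
\end{proof}

The second lemma is a form of an argument of Ribet \cite{Ri1}.

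\begin{lemma}\label{lem:goursat}
Let $E_1,\dots,E_s$ be continuous semisimple two-dimensional representations of a profinite group $G$ over $\Qb_\ell$, all with the same determinant. Suppose that, for every open subgroup $G'$, the space $\Hom_{G'}(E_b,E_c)$ is one-dimensional if $b=c$ and zero otherwise. Then the Zariski closure of the image of $G$ in $\prod_c\operatorname{GL}(E_c)$ contains $\SL_2^s$.
\end{lemma}

\begin{proof}
After shrinking $G$, we may assume that the closure is connected. It is reductive and acts irreducibly on each $E_c$. So its derived Lie algebra $\mathfrak g$ surjects onto each $\ssl(E_c)$.

Each of these surjections factors through one simple factor of $\mathfrak g$. Suppose that those for $b\neq c$ used the same factor. Then $\Hom_{\mathfrak g}(E_b,E_c)$ would be a line, so $E_c\cong E_b\otimes\chi$ for some character $\chi$. Comparing determinants gives $\chi^2=1$. Then $E_b\cong E_c$ on an open subgroup, contrary to the hypothesis. The $s$ simple factors are therefore distinct, and $\mathfrak g=\ssl_2^s$.
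\end{proof}

\end{document}
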